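\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Rot}{\mathcal{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{open}[thm]{Open problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Kirchhoff equations with large data:\\ global existence beyond
quasi-analyticity, and scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kirchhoff equation
$$u''+m(|A^{1/2}u|^{2})Au=0,$$
where $A$ is a nonnegative self-adjoint operator, for initial data of
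arbitrary size.

For a general nonlinearity, the classical global existence results for
large data require that the data be quasi-analytic, or have huge gaps
in their spectrum.  The classical scattering results require small
data.

We prove that typical data give global solutions beyond the
quasi-analytic threshold.  If $m$ is analytic and bounded away from
zero, the solution is global for all nondegenerate data whose
components decay like $\exp(-r\lambda/\log^{\alpha}\lambda)$, with
$1<\alpha\leq 2$.  On a smooth bounded domain of dimension at least
two, these data form an open dense set of full Gaussian measure.  We
also prove that in $\R^{d}$ every global solution with compactly
supported data and conserved energy scatters, up to a change of the
time variable.  Here $m$ can be any continuous increasing function, and
uniqueness is not needed.  Both results come from one monotonicity
formula.

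\bigskip
\noindent{\bf Mathematics Subject Classification:} 35L72, 35L90, 35B40,
35P25, 35R60.

\medskip
\noindent{\bf Key words:} Kirchhoff equations, global existence,
quasi-analytic classes, random data, scattering.
\end{abstract}

\section{Introduction}

Throughout this paper $A$ is a nonnegative self-adjoint operator on a
real Hilbert space $H$, whose norm and inner product are written
$|\cdot|$ and $\langle\cdot,\cdot\rangle$.  For a continuous
$m:[0,+\infty)\to[0,+\infty)$ we study the problem
\begin{equation}
u''(t)+m(|A^{1/2}u(t)|^{2})Au(t)=0,\qquad u(0)=u_{0},\quad u'(0)=u_{1}.
\label{pbm}
\end{equation}
The choice $A=-\Delta$ on an open set $\Omega\subseteq\R^{d}$ gives
Kirchhoff's equation
\begin{equation}
u_{tt}-m\Big(\int_{\Omega}|\nabla u|^{2}\,dx\Big)\Delta u=0,
\label{eq:k}
\end{equation}
the physical law being $m(\sigma)=1+\sigma$.

When $m$ is positive and Lipschitz continuous, the problem is locally
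well posed in $D(A^{3/4})\times D(A^{1/4})$, see~\cite{ap}.  When $m$
is only continuous, Ghisi and Gobbino~\cite{gg:uniq} proved that
regular enough solutions are locally unique under an explicit condition
on the data.  They also pointed out how little is understood about
solutions that lie only in the energy space.

The central question of the theory is the long-time fate of large
solutions.  Global existence has been established in four situations.
\begin{itemize}
\item The data are analytic~\cite{bernstein,as,ds:an} or
quasi-analytic~\cite{nishihara,gg:qa}.
\item The data have very large spectral
gaps~\cite{manfrin,hirosawa,gg:gap}.
\item The nonlinearity is $m(\sigma)=(a+b\sigma)^{-2}$, for which there
are further conservation laws~\cite{pohozaev,ckv}.
\item The problem is dispersive and the data are
small~\cite{gh,ds:small}.  This is also the setting of the scattering
theory, see~\cite{ghisi,yamazaki,mr}.
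\end{itemize}

Quasi-analyticity means that the components of the data at frequency
$\lambda$ decay at least like $\exp(-r\varphi(\lambda))$, where
$\int^{\infty}\varphi(\lambda)\lambda^{-2}d\lambda=+\infty$.  This
threshold goes back to 1984, and there is a good reason for it.  Ghisi
and Gobbino~\cite{gg:road,gg:bill} recently constructed a forced
Kirchhoff equation with a solution that blows up in finite time, with a
force which barely fails to be quasi-analytic.  Beyond the threshold
one should therefore not expect a theorem for all data, and it is
natural to ask about typical ones.

Our first result is that typical data of any size do cross the
threshold (Theorems~\ref{thm:global} and~\ref{thm:random}).  For
analytic nonlinearities, and in particular for the physical one, the
picture becomes the following:
\begin{eqnarray*}
\varphi(\lambda)=\lambda & \to & \mbox{all solutions are global,}\\
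\varphi(\lambda)=\lambda/\log\lambda & \to & \mbox{all solutions are global,}\\
\varphi(\lambda)=\lambda/\log^{\alpha}\lambda\quad(1<\alpha\leq 2) & \to &
\mbox{almost all solutions are global.}
\end{eqnarray*}
Our hypothesis is the opposite of a spectral gap condition: all high
frequencies have to be present.  We do not reach Gevrey or Sobolev
data, and the gain in the exponent is logarithmic.  It is however
enough to include compactly supported data.

Our second result (Theorem~\ref{thm:scatt}) describes all global
solutions in $\R^{d}$ with compactly supported data and conserved
energy.  The tension converges to a value determined by the energy
alone, and the solution approaches a free wave, evaluated at a
corrected time.  There is no smallness assumption.  The solution is
only required to lie in the energy space, and $m$ is not assumed to be
Lipschitz continuous, so the result applies in the situations where
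\cite{gg:uniq} leaves uniqueness undecided.

Both proofs exploit what we call \emph{irreversibility}.  For a wave
equation with an arbitrary time-dependent speed, the momentum lying
ahead of an outgoing characteristic can only increase.

For global existence we follow the \emph{front}, namely the highest
frequency which may have been excited.  Nishihara's argument amounts to
saying that the front needs a time of order $\varphi(2^{j})2^{-j}$ to
go from $2^{j}$ to $2^{j+1}$.  In our case these times are summable.
We show that either the front spends a time $1/j$ near $2^{j}$, or it
leaves there an energy of order $1/j$ which can never be recovered.
Blow-up would thus cost either infinite time or infinite energy.

For scattering, the largest outgoing momentum is nondecreasing.  A
virial identity shows that the energy of the solution is the least one
compatible with the limit of this momentum.  No energy is then left to
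sustain oscillations of the tension.

Several ingredients are classical.  The monotonicity formula is a form
of the Green identity of Weyl's theory, and the exponential type in
Lemma~\ref{lemma:ode} is the one of Krein and de
Branges~\cite{debranges}.  Combining these with Poisson's inequality is
typical of Szeg\H{o}'s theory.  The closest works are~\cite{mn}, on
Ces\`aro bounds for orthogonal polynomials, and~\cite{bd}, on modified
scattering for linear strings with a space-dependent density.  We also
use the approximated energies of~\cite{dgcs}, and an iterated
diagonalization in the style of~\cite{neishtadt,berry}.  Higher order
corrections of this kind were applied to Kirchhoff equations
in~\cite{manfrin,hirosawa}.

Section~\ref{sec:statements} contains the definitions, the statements,
and some examples.  The proofs are in section~\ref{sec:proofs}, and
section~\ref{sec:open} lists some questions that remain.

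\section{Preliminaries and statements}\label{sec:statements}

We set $B:=A^{1/2}$, and we write $\Pi(I)$ for the spectral projection
of $B$ on a set $I$.  The \emph{energy} of a solution is
$$E:=|u'(t)|^{2}+M(|Bu(t)|^{2}),\qquad\mbox{where}\quad
M(\sigma):=\int_{0}^{\sigma}m(s)\,ds.$$
A solution is \emph{strong} if $(u,u')$ is continuous with values in
$D(A^{3/4})\times D(A^{1/4})$.  We rely on the following local result
(see~\cite{ap}).

\begin{thmbibl}\label{thm:local}
Let $m$ be locally Lipschitz continuous, with $m\geq\nu>0$, and let
$(u_{0},u_{1})\in D(A^{3/4})\times D(A^{1/4})$.

Then (\ref{pbm}) has a unique strong solution on a maximal interval
$[0,T_{*})$, and its energy is constant.  If $T_{*}<+\infty$, then
$(u,u')$ is unbounded in $D(A^{3/4})\times D(A^{1/4})$.
\end{thmbibl}

Let us fix $\alpha\in(1,2]$, $r>0$, $\beta\in\R$, and $L>0$.  We set
$$\varphi(\lambda):=\frac{|\lambda|}{\log^{\alpha}(e^{2}+|\lambda|)},
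\qquad
w(\lambda):=(1+|\lambda|)^{\beta}\exp(-r\varphi(\lambda)).$$
We divide the frequencies into the windows $I_{n}:=[nL,(n+1)L)$, and we
write $\Pi_{n}:=\Pi(I_{n})$.  Let $X$ be the Banach space of all pairs
$(u_{0},u_{1})\in D(B)\times H$ such that
$$\|(u_{0},u_{1})\|_{X}^{2}:=|u_{0}|^{2}+\sup_{n\geq 0}
\frac{|\Pi_{n}Bu_{0}|^{2}+|\Pi_{n}u_{1}|^{2}}{w(nL)}<+\infty.$$

The next condition says that the free wave with the same data, and with
the initial speed, satisfies a matching lower bound.

\begin{defn}\label{defn:nd}
Let $(u_{0},u_{1})\in X$ and $c_{0}:=m(|Bu_{0}|^{2})$.  For real $\tau$
and $\theta$ let
$$z_{\tau,\theta}:=\sqrt{c_{0}}\,\cos(\tau B+\theta)Bu_{0}
+\sin(\tau B+\theta)u_{1}.$$
The pair $(u_{0},u_{1})$ is \emph{nondegenerate} if there exists
$\delta>0$ such that, for every $\tau$ in a dense subset of
$[0,+\infty)$,
\begin{equation}
\liminf_{n\to+\infty}\ \min_{\theta\in\R}\
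\frac{|\Pi_{n}z_{\tau,\theta}|^{2}}{w(nL)}\geq\delta.
\label{hp:nd}
\end{equation}
\end{defn}

Since (\ref{hp:nd}) is stable under small perturbations in $X$,
uniformly in $\tau$ and $\theta$, nondegenerate pairs form an open
subset of $X$.  Our first main result is the following.

\begin{thm}[Global existence]\label{thm:global}
Let $m$ be real analytic in a neighborhood of $[0,+\infty)$, with
$m\geq\nu>0$.  Let $(u_{0},u_{1})\in X$ be nondegenerate.

Then the strong solution of (\ref{pbm}) exists for every $t\geq 0$, and
$(u,u')$ is bounded in $X$ on bounded time intervals.
\end{thm}

\begin{thm}[Typical data]\label{thm:random}
Let $m$ be as in Theorem~\ref{thm:global}.  Let $A$ be the Dirichlet
Laplacian on a smooth bounded domain of $\R^{d}$, with $d\geq 2$, and
let $\{e_{k}\}$ be an orthonormal basis with
$Ae_{k}=\lambda_{k}^{2}e_{k}$.  Let $\beta=d-1$, and let $L$ be large
enough, depending only on the domain.  Let $g_{k}$, $h_{k}$ be
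independent standard Gaussian variables, and let
$s_{k}:=\exp(-r\varphi(\lambda_{k})/2)$.

Then, for every $(v_{0},v_{1})\in X$ and every real $a\neq 0$, the data
$$u_{0}=v_{0}+a\sum_{k}\frac{s_{k}}{\lambda_{k}}\,g_{k}e_{k},\qquad
u_{1}=v_{1}+a\sum_{k}s_{k}h_{k}e_{k}$$
almost surely belong to $X$ and are nondegenerate.  In particular the
solution is almost surely global, and it is global for an open dense
set of data in $X$.
\end{thm}

Our second main result concerns equation (\ref{eq:k}) with
$\Omega=\R^{d}$ and $d\geq 1$.

\begin{thm}[Scattering]\label{thm:scatt}
Let $m:[0,+\infty)\to[0,+\infty)$ be continuous.  Let us assume that
$\sigma^{2}m(\sigma)$ is strictly increasing, and that $M$ is
unbounded.  Let
$$u\in C^{0}([0,+\infty);H^{1}(\R^{d}))\cap
C^{1}([0,+\infty);L^{2}(\R^{d}))$$
be any solution of (\ref{eq:k}) with compactly supported initial data
and constant energy $E>0$.

Then the following statements hold.
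\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item As $t\to+\infty$, the quantity $\|\nabla u(t)\|_{L^{2}}^{2}$ tends
to the unique solution $\sigma_{\infty}$ of
\begin{equation}
M(\sigma_{\infty})+\sigma_{\infty}m(\sigma_{\infty})=E.
\label{th:sigma}
\end{equation}
\item Let $\tau(t):=\int_{0}^{t}m(\|\nabla u(s)\|_{L^{2}}^{2})^{1/2}ds$.
There exists a finite energy solution $v$ of $v_{tt}=\Delta v$ such
that, as $t\to+\infty$,
$$\|\nabla u(t)-\nabla v(\tau(t))\|_{L^{2}}+
\big\|u_{t}(t)-\sqrt{m(\sigma_{\infty})}\,v_{t}(\tau(t))\big\|_{L^{2}}\to 0.$$
\end{enumerate}
\end{thm}

\begin{rmk}
The assumptions of Theorem~\ref{thm:scatt} hold whenever $m$ is
continuous, nondecreasing, and positive for $\sigma>0$.  This includes
the degenerate laws $m(\sigma)=\sigma^{p}$ with $p>0$.  For
$m(\sigma)=1+\sigma$ we obtain a dichotomy: a strong solution with
compactly supported data either blows up in finite time, or scatters as
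in statement~(2), with $\sigma_{\infty}=(\sqrt{4+6E}-2)/3$.
\end{rmk}

\begin{rmk}
Nondegenerate data belong to none of the classes in the first two items
of the list in the introduction.  Indeed (\ref{hp:nd}) bounds from
below the energy of every far window by a multiple of $w(nL)$.  This
excludes quasi-analyticity, because
$\int^{\infty}\varphi(\lambda)\lambda^{-2}d\lambda<+\infty$.  It
excludes also the spectral gap conditions, which force the energy of
infinitely many windows to be exponentially small in $n$.
\end{rmk}

\begin{rmk}
Here are two deterministic examples, in which $a_{0}$ and $a_{1}$ are
arbitrary nonzero numbers.

For the clamped string $\Omega=(0,\pi)$ let $L=3$, and let
$$u_{0}=a_{0}\sum_{3\nmid k}\frac{\sqrt{w(k)}}{k}\sin kx,\qquad
u_{1}=a_{1}\sum_{3\mid k}\sqrt{w(k)}\,\sin kx.$$
These data are nondegenerate because the periodic function
$\sin^{2}\theta+\cos^{2}(\theta+\tau)+\cos^{2}(\theta+2\tau)$ never
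vanishes.

Let now $\Omega=\R^{d}$, and let $\F$ denote the unitary Fourier
transform.  By Ingham's theorem~\cite{ingham}, for
$1<\alpha'<\alpha$ there is a nonzero real function $\chi$ with compact
support such that $\F\chi=O(\exp(-|\xi|/\log^{\alpha'}|\xi|))$ at
infinity.  Convolving $\chi$ with its reflection, we can assume that
$\F\chi\geq 0$.  Let $\F h:=\F\chi*\exp(-r\varphi(|\cdot|)/2)$.  Then
$h$ has compact support and, since $\varphi$ is increasing and
subadditive on $[0,+\infty)$, $\F h$ is comparable with
$\exp(-r\varphi(|\xi|)/2)$.  For $u_{0}=a_{0}h$ and
$u_{1}=a_{1}\partial_{1}h$ we find
$$|\F z_{\tau,\theta}|^{2}=|\F h|^{2}\left(
c_{0}a_{0}^{2}|\xi|^{2}\cos^{2}(\tau|\xi|+\theta)+
a_{1}^{2}\xi_{1}^{2}\sin^{2}(\tau|\xi|+\theta)\right),$$
so that these data are nondegenerate with $\beta=d+1$.  When
$m(\sigma)=1+\sigma$, they give global scattering solutions of
arbitrary amplitude.  The same is true for all compactly supported data
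close to them in $X$.
\end{rmk}

\section{Proofs}\label{sec:proofs}

The letter $\gamma$ denotes positive constants, which may change from
line to line.  They never depend on times, on frequencies, or on the
parameters $j$, $n$, $N$, $y$ introduced below.

\subsection{Technical lemmata}

Let $c:[0,T)\to[0,+\infty)$ be continuous and bounded, and let
$\tau(t):=\int_{0}^{t}\sqrt{c}$.  For a complex frequency
$\zeta=\lambda+iy$ we consider the system
\begin{equation}
p'=\zeta q,\qquad q'=-\zeta c(t)p.
\label{sys}
\end{equation}
Let $\Phi(\zeta;s,t)$ be the matrix which maps $(p,q)(s)$ to
$(p,q)(t)$, and let $|\Phi|$ be its Hilbert--Schmidt norm.  The matrix
is entire in $\zeta$, and its norm is even in $\zeta$.  Since
$\det\Phi=1$, we have $|\Phi^{-1}|=|\Phi|$.

A direct computation gives
\begin{equation}
\frac{d}{dt}\im(p\bar q)=y\left(|q|^{2}+c|p|^{2}\right),
\label{green}
\end{equation}
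and hence the monotonicity formula
\begin{equation}
\frac{d}{dt}\left[e^{-2y\tau}\im(p\bar q)\right]=
y\,e^{-2y\tau}\,|q+i\sqrt{c}\,p|^{2}.
\label{mono}
\end{equation}

We say that $c$ is \emph{regular} if it is of class $C^{1}$ and
$c\geq\nu>0$.  In this case we set
$$V(t):=\int_{0}^{t}\frac{|c'|}{c},\qquad
D:=\begin{pmatrix}c^{1/4}&0\\0&c^{-1/4}\end{pmatrix},\qquad
\Rot(\theta):=\begin{pmatrix}\cos\theta&\sin\theta\\
-\sin\theta&\cos\theta\end{pmatrix}.$$

\begin{lemma}\label{lemma:ode}
Let $0\leq s\leq t<T$.  Then $\Phi(\cdot\,;0,t)$ has exponential type
at most $\tau(t)$, and
\begin{equation}
|\Phi(\zeta;s,t)|^{2}\leq 2\exp(\gamma|\zeta|(t-s)).
\label{est:rough}
\end{equation}
If $c$ is regular, then
\begin{equation}
|\Phi(\zeta;s,t)|^{2}\leq\gamma\exp\big(V(t)-V(s)+2|y|(\tau(t)-\tau(s))\big),
\label{est:V}
\end{equation}
and for every fixed $t$
\begin{equation}
\Phi(\lambda;0,t)=D(t)^{-1}\Rot(\lambda\tau(t))D(0)+o(1)
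\qquad\mbox{as }\lambda\to+\infty.
\label{est:wkb}
\end{equation}
\end{lemma}

\begin{proof}
Estimate (\ref{est:rough}) follows from Gronwall's lemma applied to
$|p|^{2}+|q|^{2}$.  If $\tilde c$ is positive and of class $C^{1}$, the
derivative of $e:=|q|^{2}+\tilde c|p|^{2}$ is
$$\tilde c'|p|^{2}+4y\tilde c\im(p\bar q)+2(\tilde c-c)\re(\zeta p\bar q)
\leq\Big(\frac{|\tilde c'|}{\tilde c}+2|y|\sqrt{\tilde c}+
|\zeta|\frac{|\tilde c-c|}{\sqrt{\tilde c}}\Big)e.$$
The choice $\tilde c=c$ gives (\ref{est:V}).  If instead
$c<\tilde c\leq c+\ep^{2}$ on $[0,t]$, the last bracket is at most
$|\tilde c'|/\tilde c+(2\sqrt{c}+3\ep)|\zeta|$, and this gives the
exponential type.

The vector $Z:=\Rot(-\lambda\tau)D\,(p,q)$ solves a linear system whose
coefficients are, up to the sign, $c'/(4c)$ times $\cos(2\lambda\tau)$
or $\sin(2\lambda\tau)$.  On $[0,t]$ they are bounded, and their
primitives tend to zero uniformly by the Riemann--Lebesgue lemma.  An
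integration by parts yields $Z(t)-Z(0)=o(1)|Z(0)|$, which is
(\ref{est:wkb}).
\end{proof}

Let $\psi:=-\log w$, and let us fix $N_{0}\geq e^{4}$ such that
\begin{equation}
r/2\leq\psi'(\lambda)\log^{\alpha}\lambda\leq 2r
\qquad\forall\lambda\geq N_{0}.
\label{est:psi}
\end{equation}
For $N\geq N_{0}$ we flatten the weight by setting
$w_{N}(\lambda):=w(\max\{|\lambda|,N\})$.  We write
$K_{y}(\lambda):=y/(\pi(y^{2}+\lambda^{2}))$ for the Poisson kernel.

\begin{lemma}\label{lemma:poisson}
Let $F$ be an entire function, scalar or matrix valued, such that
$|F(\zeta)|e^{-a|\im\zeta|}$ is bounded for some $a\geq 0$.  Let
$N\geq N_{0}$ and $0<|y|\leq\log^{\alpha-1}N$.

Then, with $\gamma$ depending only on $w$,
$$w_{N}(\lambda)|F(\lambda+iy)|^{2}\leq\gamma e^{2a|y|}
\big(K_{|y|}*(w_{N}|F|^{2})\big)(\lambda)\qquad\forall\lambda\in\R.$$
\end{lemma}

\begin{proof}
We can assume that $F$ is scalar and $y>0$.  Let
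$\psi_{N}:=-\log w_{N}$.  The function $|\psi_{N}'|$ is bounded by
$2r\log^{-\alpha}\max\{|\lambda|,N\}$, which is nonincreasing in
$|\lambda|$.  Therefore
$$|\psi_{N}(\lambda+\mu)-\psi_{N}(\lambda)|\leq
4r\int_{0}^{|\mu|}\frac{ds}{\log^{\alpha}\max\{s,N\}}\leq
\frac{\gamma|\mu|}{\log^{\alpha}(N+|\mu|)},$$
and hence
$$|K_{y}*\psi_{N}-\psi_{N}|\leq\gamma+\gamma y\int_{1}^{\infty}
\frac{d\mu}{\mu\log^{\alpha}(N+\mu)}\leq
\gamma+\frac{\gamma y}{\log^{\alpha-1}N}\leq\gamma.$$
Since $e^{ia\zeta}F$ is bounded in the upper half-plane, Poisson's
inequality gives
$$\log|F(\lambda+iy)|^{2}\leq 2ay+
\big(K_{y}*\log(w_{N}|F|^{2})\big)(\lambda)+(K_{y}*\psi_{N})(\lambda).$$
We take exponentials and conclude by Jensen's inequality.
\end{proof}

The last lemma says that a coefficient which varies on the time scale
$2^{-j}$ does not amplify frequencies somewhat larger than $2^{j}$.

\begin{lemma}\label{lemma:adiab}
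Let $c$ be smooth on $[0,t_{0}]$, with $0<\nu\leq c\leq\bar\nu$.  Let
$\rho>0$, and let $j$ be an integer, large enough in terms of $\nu$,
$\bar\nu$, $\rho$.  Let us assume that for every $t\in[0,t_{0}]$ there
is a holomorphic function $c_{t}$, on the disc with center $t$ and
radius $\rho2^{-j}$, such that $|c_{t}-c(t)|\leq\nu/2$, and such that
$c_{t}$ and $c$ have the same derivatives at $t$ up to order $j$.

Then $|\Phi(\lambda;0,t_{0})|\leq\gamma e^{t_{0}}$ for every
$\lambda\geq j^{2}2^{j}$, with $\gamma$ depending only on $\nu$ and
$\bar\nu$.
\end{lemma}

\begin{proof}
System (\ref{sys}) has the form
\begin{equation}
p'=\omega e^{-2\eta}q,\qquad q'=-\omega e^{2\eta}p,
\label{sys:n}
\end{equation}
with $\omega=\omega_{0}:=\lambda\sqrt{c}$ and
$\eta=\eta_{0}:=(\log c)/4$.  The variables $\xi_{1}:=e^{\eta}p$ and
$\xi_{2}:=e^{-\eta}q$ satisfy
\begin{equation}
\xi_{1}'=\omega\xi_{2}+\eta'\xi_{1},\qquad
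\xi_{2}'=-\omega\xi_{1}-\eta'\xi_{2}.
\label{sys:xi}
\end{equation}
Thus $\tilde p:=(\xi_{1}+\xi_{2})/\sqrt{2}$ and
$\tilde q:=(\xi_{2}-\xi_{1})/\sqrt{2}$ satisfy
$\tilde p'=(\omega-\eta')\tilde q$ and
$\tilde q'=-(\omega+\eta')\tilde p$.  If $|\eta'|<\omega$, this is again
of the form (\ref{sys:n}).  We can therefore iterate, with
$$\theta_{n}:=\frac{\eta_{n}'}{\omega_{n}},\qquad
\eta_{n+1}:=\frac{1}{2}\operatorname{artanh}\theta_{n},\qquad
\omega_{n+1}:=\omega_{n}\sqrt{1-\theta_{n}^{2}}.$$

For $n\leq j-1$, the values of $\eta_{n}$, $\eta_{n}'$, $\omega_{n}$ at
$t$ depend only on the derivatives of $c$ at $t$ up to order $j$.  To
estimate them we can replace $c$ by $c_{t}$.  We claim that, on the
disc with center $t$ and radius $(1-n/(j+1))\rho2^{-j}$, these
functions are holomorphic and
$$|\eta_{n}|\leq\gamma_{1}4^{-n},\qquad|\omega_{n}|\geq|\omega_{0}|/2,$$
where $\gamma_{1}\geq 1$ is a bound for $|\eta_{0}|$.  Assume this up to
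the index $n$.  On the next disc Cauchy's estimate gives
$|\eta_{n}'|\leq\gamma_{1}4^{-n}(j+1)2^{j}/\rho$.  Since
$|\omega_{0}|\geq j^{2}2^{j}\sqrt{\nu/2}$, it follows that
$|\theta_{n}|\leq 4^{-n-1}$ when $j$ is large.  Hence
$|\eta_{n+1}|\leq 4^{-n-1}$, and
$|\omega_{n+1}/\omega_{0}|^{2}\geq\prod_{k\geq 1}(1-16^{-k})\geq 1/4$.
This proves the claim.

In particular $|\eta_{j-1}'|\leq 1$ on $[0,t_{0}]$ when $j$ is large.
So at the step $n=j-1$ the solutions of (\ref{sys:xi}) grow at most by
a factor $e^{t_{0}}$.  The composition of all the changes of variables,
and its inverse, have operator norm at most
$\exp\sum_{n}|\eta_{n}|\leq\gamma$.
\end{proof}

\subsection{Irreversibility}

The following estimate is the core of the proof of
Theorem~\ref{thm:global}.  The average energy seen near a frequency
during a short time interval is still there, up to a constant factor,
at every later time.  This holds whatever the coefficient does in the
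meantime.

\begin{prop}\label{prop:irr}
Let $c$ be regular, let $N\geq N_{0}$, and let $y:=\log^{\alpha-1}N$.
Let $0\leq s\leq t'\leq t''<T$, with $y(t'-s)\leq 1$.

Then for every $\lambda\in\R$
\begin{equation}
y\int_{s}^{t'}w_{N}(\lambda)|\Phi(\lambda;s,t)|^{2}\,dt\leq
\gamma\big(K_{2y}*(w_{N}|\Phi(\cdot\,;s,t'')|^{2})\big)(\lambda),
\label{th:irr}
\end{equation}
where $\gamma$ depends only on $w$, $\nu$, and $\sup c$.
\end{prop}

\begin{proof}
Let $F(\zeta,t):=\Phi(\zeta;s,t)$.  By (\ref{est:V}),
Lemma~\ref{lemma:poisson} applies to $F(\cdot,t)$, and to its
translates, with $a=\tau(t)-\tau(s)$.  For $t\leq t'$ we have
$ay\leq\gamma$.  Applying the lemma to $F(\cdot+iy,t)$ at height $-y$,
we obtain
\begin{equation}
w_{N}|F(\cdot,t)|^{2}\leq\gamma K_{y}*\big(w_{N}|F(\cdot+iy,t)|^{2}\big)
\qquad\forall t\in[s,t'].
\label{irr1}
\end{equation}

Let $(p,q)$ be a column of $F(\lambda+iy,\cdot)$.  It is real at time
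$s$, so (\ref{green}) and (\ref{mono}) give
$$y\int_{s}^{t'}(|q|^{2}+c|p|^{2})\,dt=\im(p\bar q)(t')\leq
e^{-2y(\tau(t'')-\tau(t'))}\im(p\bar q)(t'').$$
We sum over the two columns, and then we apply
Lemma~\ref{lemma:poisson} to $F(\cdot,t'')$.  The product of the two
exponential factors is $e^{2y(\tau(t')-\tau(s))}\leq\gamma$, and
therefore
\begin{equation}
y\int_{s}^{t'}w_{N}|F(\cdot+iy,t)|^{2}\,dt\leq
\gamma K_{y}*\big(w_{N}|F(\cdot,t'')|^{2}\big).
\label{irr2}
\end{equation}
Since $K_{y}*K_{y}=K_{2y}$, estimate (\ref{th:irr}) follows from
(\ref{irr1}) and (\ref{irr2}).
\end{proof}

\subsection{Global existence}

We prove Theorem~\ref{thm:global}.  Let $u$ be the maximal strong
solution, and let
$$Y(t):=(Bu(t),u'(t)),\qquad c(t):=m(|Bu(t)|^{2}),\qquad
\mu(I):=|\Pi(I)Y(0)|^{2}.$$
By energy conservation $|Y|$ and $c$ are bounded.  The coefficient $c$
is regular, and
\begin{equation}
V'(t)\leq\gamma|B^{1/2}Y(t)|^{2}.
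\label{est:V'}
\end{equation}
By the spectral theorem $Y(t)=\Phi(B;s,t)Y(s)$.  Hence (\ref{est:V})
shows that $(u,u')$ is bounded in $X$ on every interval
$[0,t_{0})$, with $t_{0}$ finite, on which $V$ is bounded.  In
particular $Y(t)$ lies in the domain of every power of $B$, and $c$ is
smooth.

It remains to prove that $T_{*}=+\infty$.  Let us assume by
contradiction that $T_{*}$ is finite.  By Theorem~\ref{thm:local} we
then have $V(t)\to+\infty$ as $t\to T_{*}$.

\paragraph{The energy controls the fundamental matrix}

We claim that
\begin{equation}
\sup_{t<T_{*}}\int_{\R}w(\lambda)|\Phi(\lambda;0,t)|^{2}\,d\lambda<+\infty.
\label{est:mean}
\end{equation}
This is the only point where nondegeneracy is used.

Let $N\geq N_{0}$ be a large number to be chosen, with
$y:=\log^{\alpha-1}N\geq 2L$.  We take $s<T_{*}$ such that
$y(\tau(T_{*})-\tau(s))\leq 1$, and such that (\ref{hp:nd}) holds for
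$\tau=\tau(s)$.  We observe that
$$(\cos\theta,\sin\theta)\,\Rot(\tau B)D(0)Y(0)=c_{0}^{-1/4}z_{\tau,\theta}.$$
Thus by (\ref{est:wkb}) there exists $n_{1}\geq N/L$, depending on $s$,
such that
\begin{equation}
w(nL)|C|^{2}\leq\gamma|C\,\Pi_{n}Y(s)|^{2},\qquad
|\Pi_{n}Y(s)|^{2}\leq\gamma w(nL)
\label{est:frame}
\end{equation}
for every $n\geq n_{1}$ and every real $2\times 2$ matrix $C$.  Here
$\gamma$ does not depend on $s$.

For $t\in[s,T_{*})$ let $F:=\Phi(\cdot\,;s,t)$, and let $d_{n}$ be the
supremum of $|F'|$ in $I_{n}$.  For every $\lambda\in I_{n}$ we have
$$|\Pi_{n}Y(t)-F(\lambda)\Pi_{n}Y(s)|\leq Ld_{n}|\Pi_{n}Y(s)|.$$
We use (\ref{est:frame}) with $C=F(\lambda)$, we integrate over
$I_{n}$, and we sum.  This gives
\begin{equation}
\int_{n_{1}L}^{\infty}w_{N}|F|^{2}\,d\lambda\leq
\gamma|Y(t)|^{2}+\gamma\sum_{n\geq n_{1}}w(nL)d_{n}^{2}.
\label{est:sample}
\end{equation}
Cauchy's estimate on discs of radius $y/2$ shows that
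$$d_{n}^{2}\leq\frac{\gamma}{y^{4}}\int_{-y}^{y}\int_{nL-y}^{nL+y}
|F(\lambda+i\eta)|^{2}\,d\lambda\,d\eta.$$
By (\ref{est:psi}), $w_{N}$ is comparable with $w(nL)$ on
$[nL-y,nL+y]$.  Each point lies in at most $\gamma y$ of these
intervals.  Hence by Lemma~\ref{lemma:poisson}
$$\sum_{n\geq n_{1}}w(nL)d_{n}^{2}\leq\frac{\gamma}{y^{3}}
\int_{-y}^{y}\int_{\R}w_{N}(\lambda)|F(\lambda+i\eta)|^{2}\,d\lambda\,d\eta
\leq\frac{\gamma}{y^{2}}\int_{\R}w_{N}|F|^{2}\,d\lambda.$$

The last integral is finite by (\ref{est:V}), and its integrand is
even.  The contribution of $|\lambda|\leq n_{1}L$ is bounded uniformly
in $t$ by (\ref{est:rough}).  If $N$ is large enough, the remaining
part is absorbed by the left-hand side of (\ref{est:sample}).  So
$\int w_{N}|F|^{2}$ is bounded uniformly in $t\in[s,T_{*})$.  Since
$\Phi(\lambda;0,t)$ is bounded for $\lambda\in\R$ and $t\leq s$, this
proves (\ref{est:mean}).

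\paragraph{The front}

From now on $j$ is a large integer.  Let $t_{j}$ be the first time such
that
$$V(t_{j})=\psi(2^{j})/2.$$
The sequence $t_{j}$ increases to $T_{*}$.  For $t\leq t_{j}$ and
$\lambda\geq 2^{j}$, estimate (\ref{est:V}) gives
$|\Phi(\lambda;0,t)|^{2}\leq\gamma w(\lambda)^{-1/2}$.  Since
$\mu(I_{n})\leq\gamma w(nL)$, for $t\leq t_{j}$ and $0\leq k\leq j$ we
deduce that
\begin{equation}
|B^{k/2}\Pi((2^{j},+\infty))Y(t)|^{2}\leq
\gamma\int_{\lambda>2^{j}}\lambda^{\log_{2}\lambda}\,w(\lambda)^{-1/2}\,d\mu(\lambda)
\leq 1.
\label{est:tail}
\end{equation}

We claim that the frequencies ahead of the front are not amplified:
\begin{equation}
|\Phi(\lambda;0,t_{j})|\leq\gamma\qquad\forall\,|\lambda|\geq j^{2}2^{j}.
\label{est:ahead}
\end{equation}
To see this we write $Y=(Y_{1},Y_{2})$, and we introduce the moments
$$x_{k}:=\frac{\langle B^{k}Y_{1},Y_{1}\rangle}{2^{jk}},\qquad
y_{k}:=\frac{\langle B^{k}Y_{1},Y_{2}\rangle}{2^{jk}},\qquad
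z_{k}:=\frac{\langle B^{k}Y_{2},Y_{2}\rangle}{2^{jk}}.$$
By (\ref{est:tail}) they are bounded by $\gamma$ for $t\leq t_{j}$ and
$k\leq j$.  Moreover $c=m(x_{0})$, and
$$x_{k}'=2^{j+1}y_{k+1},\qquad
y_{k}'=2^{j}\big(z_{k+1}-m(x_{0})x_{k+1}\big),\qquad
z_{k}'=-2^{j+1}m(x_{0})y_{k+1}.$$

Given $t\leq t_{j}$, we keep the equations with $k\leq j$, we replace
the moments of index $j+1$ by zero, and we solve this finite system
starting from the true values at time $t$.  By induction, the
derivatives of order $n$ at $t$ of the unknowns of index $k$ are the
true ones whenever $n+k\leq j$.

Since $m$ is analytic, the vector field is $2^{j}$ times a map which is
holomorphic, bounded, and Lipschitz continuous in a complex ball around
the initial point.  If we use the maximum norm, the radius and the
bounds do not depend on $j$ and $t$.  By Picard's theorem the solution
is holomorphic in a disc of radius $\rho2^{-j}$ around $t$, with
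$\rho>0$ independent of $j$ and $t$.  Reducing $\rho$ if necessary, in
this disc $m(x_{0})$ differs from $c(t)$ by at most $\nu/2$.  So
Lemma~\ref{lemma:adiab} applies and, since $t_{j}<T_{*}$, it gives
(\ref{est:ahead}).

\paragraph{A fast front leaves energy behind}

Let us set
$$i(j):=j-\lceil 7\log_{2}j\rceil,\qquad N:=2^{j}j^{-3},\qquad
J_{j}:=[2N,2^{j+1}],\qquad J_{j}^{*}:=[N,2^{j+2}].$$
We say that $j$ is \emph{fast} if $t_{j+1}-t_{i(j)}\leq 1/j$, and
\emph{slow} otherwise.  We claim that, for every large fast $j$,
\begin{equation}
\int_{J_{j}^{*}}w(\lambda)|\Phi(\lambda;0,t'')|^{2}\,d\lambda\geq\frac{1}{\gamma j}
\qquad\forall t''\in[t_{j+1},T_{*}).
\label{est:deposit}
\end{equation}

First of all, the front cannot advance unless there is energy in
$J_{j}$.  Indeed (\ref{est:V'}) and (\ref{est:tail}) give
$V'\leq\gamma(N+2^{j}|\Pi(J_{j})Y|^{2})$ on $[t_{j},t_{j+1}]$.  By
(\ref{est:psi}), on this interval $V$ increases by at least
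$2^{j}j^{-\alpha}/\gamma$.  Since $N=o(2^{j}j^{-\alpha})$, we obtain
\begin{equation}
\int_{t_{j}}^{t_{j+1}}|\Pi(J_{j})Y(t)|^{2}\,dt\geq\frac{1}{\gamma j^{\alpha}}.
\label{est:pump}
\end{equation}

Now let $s:=t_{i(j)}$ and $F(\lambda,t):=\Phi(\lambda;s,t)$.  Since
$i(j)^{2}2^{i(j)}\leq Nj^{-2}$, estimate (\ref{est:ahead}) shows that,
for $|\lambda|\geq Nj^{-2}$ and $t\in[s,T_{*})$,
\begin{equation}
\gamma^{-1}|\Phi(\lambda;0,t)|\leq|F(\lambda,t)|\leq\gamma|\Phi(\lambda;0,t)|.
\label{est:equiv}
\end{equation}
In the same range $w_{N}\leq w$.  For $|\lambda|\leq Nj^{-2}$ we use
(\ref{est:rough}) instead.  Since $\psi(N)\geq Nj^{-2}/\gamma$, and
$T_{*}-s\to 0$ as $j\to+\infty$, we find that
$w_{N}|F|^{2}\leq w(N)^{1/2}\leq 1/N$ in this second range.  Recalling
(\ref{est:mean}), we conclude that
\begin{equation}
\int_{\R}w_{N}(\lambda)|F(\lambda,t)|^{2}\,d\lambda\leq\gamma
\qquad\forall t\in[s,T_{*}).
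\label{est:meanF}
\end{equation}

The number $y:=\log^{\alpha-1}N$ satisfies
$j^{\alpha-1}/\gamma\leq y\leq j$.  As $j$ is fast, we can apply
Proposition~\ref{prop:irr} with $t'=t_{j+1}$.  We integrate
(\ref{th:irr}) over $J_{j}$ with respect to the measure $d\mu/w$.  By
(\ref{est:pump}) and (\ref{est:equiv}), the left-hand side becomes at
least $yj^{-\alpha}/\gamma$.  Therefore
$$\frac{1}{j}\leq\gamma\int_{\R}G(\lambda')\,w_{N}(\lambda')|F(\lambda',t'')|^{2}\,d\lambda',
\qquad
G(\lambda'):=\int_{J_{j}}K_{2y}(\lambda-\lambda')\frac{d\mu(\lambda)}{w(\lambda)}.$$
The measure $d\mu/w$ gives mass at most $\gamma$ to each interval of
length one, and $y\geq 1$.  Thus $G\leq\gamma$ everywhere.  Points
outside $J_{j}^{*}$ have distance at least $N$ from $J_{j}$, so at
those points $G\leq\gamma y/N$.  By (\ref{est:equiv}) and
(\ref{est:meanF}) we obtain
$$\frac{1}{j}\leq\gamma\int_{J_{j}^{*}}w(\lambda)|\Phi(\lambda;0,t'')|^{2}\,d\lambda
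+\gamma\frac{y}{N}.$$
Since $y/N\leq j^{4}2^{-j}$, this proves (\ref{est:deposit}).

\paragraph{Conclusion}

A given $\lambda$ belongs to $J_{j}^{*}$ only if
$j-3\log_{2}j\leq\log_{2}\lambda\leq j+2$.  A given interval
$[t_{k},t_{k+1}]$ is contained in $[t_{i(j)},t_{j+1}]$ only if
$i(j)\leq k\leq j$.  In both cases the sum of $1/\log j$ over the
admissible large indices $j$ is bounded by an absolute constant.

For any finite set of fast indices we can use (\ref{est:deposit}) with
a common $t''$.  Hence
$$\sum_{j\ \mathrm{fast}}\frac{1}{j\log j}\leq
\gamma\sup_{t<T_{*}}\int_{\R}w(\lambda)|\Phi(\lambda;0,t)|^{2}\,d\lambda<+\infty.$$
On the other hand
$$\sum_{j\ \mathrm{slow}}\frac{1}{j\log j}\leq
\sum_{j}\frac{t_{j+1}-t_{i(j)}}{\log j}\leq\gamma T_{*}<+\infty.$$
This contradicts the divergence of $\sum 1/(j\log j)$.\qed

\subsection{Random data}

We prove Theorem~\ref{thm:random}.  By Weyl's law with sharp
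remainder~\cite{seeley}, the number of $\lambda_{k}\leq\lambda$ is
$C_{\Omega}\lambda^{d}+O(\lambda^{d-1})$, with $C_{\Omega}>0$.  So, if
$L$ is large, the number of $\lambda_{k}$ in $I_{n}$ is comparable with
$n^{d-1}$ for every large $n$.  It follows that
$\sum_{\lambda_{k}\in I_{n}}s_{k}^{2}$ is comparable with $w(nL)$, and
that each term of this sum is at most $\gamma w(nL)/n$.

Let $Y_{k}^{1}$ and $Y_{k}^{2}$ be the components of $Bu_{0}$ and
$u_{1}$.  They are independent Gaussian variables with variance
$a^{2}s_{k}^{2}$.  For rational $\tau$, and $l,l'\in\{1,2\}$, let
$$\Sigma_{n}^{l,l'}(\tau):=\sum_{\lambda_{k}\in I_{n}}
e^{2i\lambda_{k}\tau}\,Y_{k}^{l}Y_{k}^{l'}.$$
Since $(v_{0},v_{1})\in X$, the variance of this sum is at most
$\gamma w(nL)^{2}/n$.  The $L^{2}$ and $L^{4}$ norms of Gaussian
polynomials of degree at most two are equivalent, so the centered
fourth moment is at most $\gamma w(nL)^{4}/n^{2}$.  Summing over $n$ we
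see that, almost surely, for every $l$, $l'$, and every rational
$\tau$,
$$\Sigma_{n}^{l,l'}(\tau)=\mathbb{E}\,\Sigma_{n}^{l,l'}(\tau)+o(w(nL)).$$

The case $\tau=0$ shows that $(u_{0},u_{1})\in X$.  Moreover
$|\Pi_{n}z_{\tau,\theta}|^{2}$ is a linear combination of the real and
imaginary parts of $\Sigma_{n}^{l,l'}(0)$ and
$\Sigma_{n}^{l,l'}(\tau)$, with coefficients bounded in terms of
$c_{0}$.  We replace these sums by their expectations, and we discard
the nonnegative contribution of $(v_{0},v_{1})$.  Uniformly in $\theta$
we find
$$|\Pi_{n}z_{\tau,\theta}|^{2}\geq
a^{2}\min\{1,\nu\}\sum_{\lambda_{k}\in I_{n}}s_{k}^{2}-o(w(nL)),$$
which proves (\ref{hp:nd}).  Letting $a\to 0$ along a sequence, we see
that nondegenerate pairs are dense in $X$.\qed

\subsection{A variable change}

We turn to Theorem~\ref{thm:scatt}.  Let us set
$$\sigma(t):=\|\nabla u(t)\|_{L^{2}}^{2},\qquad
k(t):=\|u_{t}(t)\|_{L^{2}}^{2},\qquad c:=m(\sigma),\qquad b:=\sqrt{c}.$$
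These functions are continuous and, since $M$ is unbounded, they are
bounded.  Let the data be supported in the ball of radius $R_{0}$
centered at the origin, and let $R(t):=R_{0}+\tau(t)$.

We decompose $u$ into plane waves, and we measure positions from the
wave front.  Let $\{e_{l}\}$ be a real orthonormal basis of
$L^{2}(S^{d-1})$, with the counting measure if $d=1$.  For
$\lambda\in\R$ let $U(\lambda,t)\in\ell^{2}$ be the vector with
components
$$U_{l}(\lambda,t):=\frac{1}{\sqrt{2}}\int_{S^{d-1}}
\F u(\lambda\omega,t)\,e_{l}(\omega)\,d\omega.$$
The pair $(\lambda U,U_{t})$ solves (\ref{sys}) componentwise.  At
$t=0$ it is an entire function of exponential type at most $R_{0}$.  By
Lemma~\ref{lemma:ode}, at time $t$ it is entire of type at most $R(t)$.

For $\im\zeta\geq 0$ we set
$(p,q):=(-i\zeta)^{(d-1)/2}(\zeta U,U_{t})$, with the principal branch
of the power.  With the convention
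$\hat f(\zeta)=(2\pi)^{-1/2}\int e^{i\zeta x}f(x)\,dx$, we define
$f(\cdot,t)$ and $g(\cdot,t)$ in $L^{2}(\R;\ell^{2})$ by requiring
that, for real $\zeta$,
\begin{equation}
\hat f=-ie^{i\zeta R(t)}p,\qquad\hat g=e^{i\zeta R(t)}q.
\label{defn:fg}
\end{equation}
Since $u$ is real, so are $f$ and $g$.  By Plancherel's theorem they
are continuous in $t$, and
\begin{equation}
\int|f|^{2}dx=\sigma(t),\qquad\int|g|^{2}dx=k(t),\qquad
\int\langle f,g\rangle\,dx=0.
\label{eq:norms}
\end{equation}
Indeed the last integral is one half of the integral of
$\lambda|\lambda|^{d-1}\im(\F u\,\overline{\F u_{t}})(\lambda\omega)$
over $\R\times S^{d-1}$, and this function is odd under
$(\lambda,\omega)\mapsto(-\lambda,-\omega)$.

The momentum lying within distance $x$ from the wave front is
$$P(x,t):=\int_{-\infty}^{x}\langle f(x',t),g(x',t)\rangle\,dx'.$$

\begin{lemma}\label{lemma:P}
The functions $f$ and $g$ vanish for $x<0$, and (\ref{defn:fg}) holds
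in the upper half-plane.  The function $P$ is integrable in $x$ and
nondecreasing in $t$.  Moreover
\begin{equation}
\int_{0}^{\infty}\big(P(x,t)-P(x,0)\big)\,dx=\frac{1}{2}\int_{0}^{t}(k+c\sigma)\,ds,
\label{virial}
\end{equation}
and for every $\ep>0$
\begin{equation}
\int_{2R(t)+\ep t}^{\infty}|P(x,t)|\,dx=o(t)\qquad\mbox{as }t\to+\infty.
\label{est:Ptail}
\end{equation}
\end{lemma}

\begin{proof}
If $d$ is odd, then $p$ and $q$ are entire.  By the Paley--Wiener
theorem $f$ and $g$ are supported in $[0,2R(t)]$.  By (\ref{eq:norms})
the same is true for $P$.

If $d$ is even, the same argument shows that
$\hat f=(-i\zeta)^{1/2}\hat f_{1}$ and
$\hat g=(-i\zeta)^{1/2}\hat g_{1}$, where $f_{1}$ and $g_{1}$ are square
integrable and supported in $[0,2R(t)]$.  This means that
$f=\partial_{x}(\pi^{-1/2}x_{+}^{-1/2}*f_{1})$, and similarly for $g$.
The first statement follows.  For $x>2R(t)$ we also obtain
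$|f(x,t)|\leq(x-2R(t))^{-3/2}\|f_{1}\|_{L^{1}}$, and similarly for $g$.
Hence by (\ref{eq:norms})
$$|P(x,t)|\leq R(t)\,\|f_{1}\|_{L^{2}}\|g_{1}\|_{L^{2}}\,(x-2R(t))^{-2}.$$
For $t\geq\Lambda>0$ we use (\ref{est:rough}) where
$|\lambda|\leq\Lambda/t$, and (\ref{eq:norms}) elsewhere, to find
$$\|f_{1}\|_{L^{2}}^{2}+\|g_{1}\|_{L^{2}}^{2}=
\int_{\R}\frac{|p|^{2}+|q|^{2}}{|\lambda|}\,d\lambda\leq
\gamma e^{\gamma\Lambda}+\gamma\frac{t}{\Lambda},$$
with $\gamma$ independent of $\Lambda$.  So these squared norms are
$o(t)$.  Since $R(t)=O(t)$, this proves (\ref{est:Ptail}).

In any dimension, (\ref{sys}) and (\ref{defn:fg}) say that
\begin{equation}
f_{t}=g_{x}-bf_{x},\qquad g_{t}=cf_{x}-bg_{x}.
\label{sys:fg}
\end{equation}
For solutions which are smooth in $x$ this implies
$\partial_{t}\langle f,g\rangle=\frac{1}{2}\partial_{x}|g-bf|^{2}$.  We
mollify in $x$, we integrate, and we pass to the limit.  For $t'<t$ and
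almost every $x$ we obtain
$$P(x,t)-P(x,t')=\frac{1}{2}\int_{t'}^{t}|g(x,s)-b(s)f(x,s)|^{2}\,ds.$$
As $P$ is continuous in $x$, it is nondecreasing in $t$ for every $x$.
Integrating in $x$, and using (\ref{eq:norms}), we get (\ref{virial}).
\end{proof}

\subsection{Convergence of the tension}

We prove statement (1) of Theorem~\ref{thm:scatt}.  Let
$h(\sigma):=\sigma^{2}m(\sigma)$.  For $0<\sigma_{1}<\sigma_{2}$ we have
$M(\sigma_{2})-M(\sigma_{1})\geq
h(\sigma_{1})(1/\sigma_{1}-1/\sigma_{2})$.  So from $\sigma_{1}$ to
$\sigma_{2}$ the function $M(\sigma)+\sigma m(\sigma)$ increases by at
least $(h(\sigma_{2})-h(\sigma_{1}))/\sigma_{2}>0$.  Therefore
(\ref{th:sigma}) has a unique solution.  Both $\sigma_{\infty}$ and
$b_{\infty}:=\sqrt{m(\sigma_{\infty})}$ are positive.

The function $Q(t):=\sup_{x}P(x,t)$ is nonnegative and nondecreasing.
Since $\langle f,g\rangle$ has zero integral,
\begin{equation}
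2Q(t)\leq\int|\langle f,g\rangle|\,dx\leq\sqrt{k(t)\sigma(t)}.
\label{est:Q}
\end{equation}
Thus $Q(t)$ has a finite limit $Q_{\infty}$.  By (\ref{est:Ptail}), for
every $\ep>0$ the left-hand side of (\ref{virial}) is at most
$(2\tau(t)+\ep t)Q_{\infty}+o(t)$.  It follows that
$$\limsup_{t\to+\infty}\frac{1}{t}\int_{0}^{t}(k+b^{2}\sigma-4bQ_{\infty})\,ds\leq 0.$$
Hence $(k,\sigma,b)$ has a limit point $(k_{*},\sigma_{*},b_{*})$ at
infinity such that
$$k_{*}+b_{*}^{2}\sigma_{*}\leq 4b_{*}Q_{\infty}\leq 2b_{*}\sqrt{k_{*}\sigma_{*}},$$
where the second inequality comes from (\ref{est:Q}).  This forces
$k_{*}=b_{*}^{2}\sigma_{*}$, with equality throughout.  Since
$k_{*}+M(\sigma_{*})=E$, we conclude that $\sigma_{*}=\sigma_{\infty}$
and
\begin{equation}
2Q_{\infty}=b_{\infty}\sigma_{\infty}.
\label{eq:Qinf}
\end{equation}

Let us consider $\Psi(\sigma):=4Q_{\infty}^{2}/\sigma+M(\sigma)$.  By
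(\ref{eq:Qinf}) its derivative is
$(h(\sigma)-h(\sigma_{\infty}))/\sigma^{2}$.  So $\sigma_{\infty}$ is
its only minimum point, and $\Psi(\sigma_{\infty})=E$.  Let now
$(\bar k,\bar\sigma)$ be any limit point of $(k,\sigma)$ at infinity.
By (\ref{est:Q}) we have $\bar k\bar\sigma\geq 4Q_{\infty}^{2}>0$, and
hence $\Psi(\bar\sigma)\leq\bar k+M(\bar\sigma)=E$.  Thus
$\bar\sigma=\sigma_{\infty}$.

We have proved that $\sigma(t)\to\sigma_{\infty}$.  As a consequence
$b(t)\to b_{\infty}$ and $k(t)\to b_{\infty}^{2}\sigma_{\infty}$.

\subsection{Scattering}

To prove statement (2) we show that $W:=g+bf$ converges in
$L^{2}(\R;\ell^{2})$ as $t\to+\infty$.

\paragraph{Weak convergence}

Let us fix an index $l$, and $\zeta=\lambda+iy$ with $y>0$.  Since $f$
and $g$ are bounded in $L^{2}$ and vanish for $x<0$, the components
$\hat f_{l}(\zeta,t)$ and $\hat g_{l}(\zeta,t)$ are bounded in $t$.  By
(\ref{sys:fg}) they are also Lipschitz continuous in $t$.  For
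$S_{l}:=\re(\hat f_{l}\,\overline{\hat g_{l}})$, formula (\ref{mono})
reads
$$\partial_{t}S_{l}=y\,|\hat g_{l}-b\hat f_{l}|^{2}.$$
So $S_{l}(\zeta,t)$ increases to a finite limit
$S_{l}^{\infty}(\zeta)$.  The function $\hat g_{l}-b\hat f_{l}$ is
square integrable and uniformly continuous in time, hence it tends to
zero.  Therefore
\begin{equation}
|\hat W_{l}(\zeta,t)|^{2}=4bS_{l}+|\hat g_{l}-b\hat f_{l}|^{2}
\to 4b_{\infty}S_{l}^{\infty}(\zeta).
\label{eq:modulus}
\end{equation}

It follows that the transforms of any two weak limit points of
$W_{l}(\cdot,t)$ have the same modulus in the upper half-plane.  Being
holomorphic, they differ by a constant factor of modulus one.  Since
$W_{l}$ is real, there are at most two weak limit points.  But the weak
limit set of a bounded continuous curve is connected, so there is only
one.  As this holds for every $l$, the function $W(\cdot,t)$ has a weak
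limit $W^{\infty}$.

\paragraph{Convergence of the norms}

By Plancherel's theorem, monotone convergence, and (\ref{eq:modulus}),
for every $y>0$ we have
$$\lim_{t\to+\infty}\int_{0}^{\infty}e^{-2yx}\langle f,g\rangle\,dx=
\sum_{l}\int_{\R}S_{l}^{\infty}(\lambda+iy)\,d\lambda=
\frac{1}{4b_{\infty}}\int_{0}^{\infty}e^{-2yx}|W^{\infty}|^{2}\,dx.$$
We integrate by parts on both sides, and we use the injectivity of the
Laplace transform.  For almost every $x>0$ this gives
$$4b_{\infty}\lim_{t\to+\infty}P(x,t)=\int_{0}^{x}|W^{\infty}|^{2}\,dx'.$$
Since $P$ is continuous in $x$ and nondecreasing in $t$, we deduce that
$4b_{\infty}Q_{\infty}\leq\|W^{\infty}\|_{L^{2}}^{2}$.  On the other
hand, by (\ref{eq:norms}) and (\ref{eq:Qinf}),
$$\|W(\cdot,t)\|_{L^{2}}^{2}=k+c\sigma\to
2b_{\infty}^{2}\sigma_{\infty}=4b_{\infty}Q_{\infty}.$$
The weak convergence is therefore strong.

Finally,
$\hat W=e^{i\lambda R(t)}(-i\lambda)^{(d-1)/2}(U_{t}-ib\lambda U)$.
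Restricting to $\lambda>0$, we see that
$e^{i\tau(t)B}(u_{t}-ibBu)$ converges in $L^{2}(\R^{d};\mathbb{C})$ to
some $Z$, where $B=(-\Delta)^{1/2}$.  Let $v$ be a real finite energy
solution of $v_{tt}=\Delta v$ such that
$$v_{t}(t)-iBv(t)=b_{\infty}^{-1}e^{-itB}Z.$$
Taking real and imaginary parts, and recalling that
$b(t)\to b_{\infty}$, we obtain statement~(2).\qed

\section{Open problems}\label{sec:open}

We close with three questions suggested by the proofs.

The first one is about the regularity of typical data.  Roughly
speaking, our argument shows that a front which spends a time $T_{j}$
near the frequency $2^{j}$ leaves there an energy
$\varphi(2^{j})2^{-j}/T_{j}$.  For $\alpha>2$ both sequences can be
summable, and a new idea is needed.

\begin{open}
Let $m(\sigma)=1+\sigma$.  Is the solution almost surely global for
Gaussian data as in Theorem~\ref{thm:random}, with $v_{0}=v_{1}=0$,
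when $s_{k}=\exp(-\lambda_{k}^{\theta})$ with $\theta\in(0,1)$, or when
$s_{k}$ is a large negative power of $\lambda_{k}$?
\end{open}

The second one is about the change of time in Theorem~\ref{thm:scatt}.
We proved that $\tau'(t)\to\sqrt{m(\sigma_{\infty})}$, but without a
rate.

\begin{open}
For $m(\sigma)=1+\sigma$ and compactly supported data, does
$\tau(t)-\sqrt{m(\sigma_{\infty})}\,t$ have a finite limit?
\end{open}

The third one is about higher norms.  Theorem~\ref{thm:scatt} prevents
a positive amount of energy from escaping to infinite frequency as
$t\to+\infty$, but it does not exclude weaker cascades.

\begin{open}
Are the Sobolev norms of $(\nabla u,u_{t})$ bounded along every global
solution in $\R^{d}$ with smooth compactly supported data?
\end{open}

\end{document}
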